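# Formal solutions from the local Gröbner fan: a Newton–Puiseux theorem for linear partial differential systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every consistent system of linear partial differential equations with power series coefficients has a formal solution $e^\Phi$ at the origin. Here $\Phi$ is a Puiseux series, supported in a translate of a rational cone, whose coefficients are polynomials in $\log x_1,\dots,\log x_n$. No holonomicity, regularity or non-degeneracy is assumed. The initial ideals of the system decide exactly which monomials can start $\Phi$, and the solutions $e^\Phi f$, with $f$ a series of the same kind, determine the Weyl closure of the system.

## Introduction

Fabry [Fa] showed that a linear ordinary differential equation has, at a singular point, a basis of formal solutions built from exponentials, powers, logarithms and Puiseux series; see also Turrittin [Tu]. The exponentials are read from the Newton polygon. In several variables the polygon is replaced by the local Gröbner fan of an ideal of differential operators. This fan was constructed by Assi, Castro-Jiménez and Granger [ACG], and Bahloul and Takayama [BT] proved that it is a polyhedral fan.

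Does the fan produce solutions, as the polygon does? For regular holonomic ideals it does, by Saito, Sturmfels and Takayama [SST]. The formal structure of irregular holonomic systems was found by Kedlaya [Ke] and Mochizuki [Mo]. Without holonomicity, even one equation may have no solution of Fabry's type [AC]. Adding equations does not lead back to the holonomic case, since the Weyl algebra has simple non-holonomic modules [St]. We prove that the answer is positive for every system, once logarithms are allowed inside the exponential.

To see what has to be proved, consider Newton's method for one operator $P=\sum a_\nu(x)\theta^\nu$, where $\theta_i=x_i\partial_i$. If $x^\alpha$ is a large monomial, then $\theta_i$ acts on $\exp(cx^\alpha+\cdots)$ approximately as multiplication by $c\alpha_ix^\alpha$. So $c\alpha$ must be a zero of the corresponding initial form of $P$. The method chooses a face of the Newton polyhedron, intersects the zero set of its initial form with the line $\mathbb C\alpha$, conjugates $P$ by $\exp(cx^\alpha)$, and starts again.

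For an ideal, the zero set may have any codimension, so a dimension count gives no reason for it to meet a line. Moreover the method may stop at once, even for one operator.

**Example.** Let $P=x_1^2\theta_1\theta_2-1$. The only candidate is $\alpha=(-1,0)$, and the hyperbola $\xi_1\xi_2=1$ misses the line $\mathbb C\alpha$. Nevertheless $x_2^{-1/2}\exp(x_1^{-2})$ is a solution. Its exponent is twice the one predicted by the polyhedron.

In this example the line is an asymptotic direction of the zero set. We call this *resonance*. We shall see that the compatibility conditions of a system force its initial variety to meet the line when there is no resonance. When there is one, we go up to a slightly larger exponent and give it a transcendental coefficient. The system then becomes a connection of finite rank over a skew field, and we solve it by a version of Turrittin's theorem.

We give two applications. The first is a Nullstellensatz for linear systems at a singular point. The second is that the least exponential growth of a solution is a piecewise linear function of the weight, which can be read from the local Gröbner fan. All our solutions are formal, and nothing is claimed about convergence.

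## 1. Definitions and statement of the main results

Let $x=(x_1,\dots,x_n)$, $\theta_i=x_i\partial_i$ and $\mathbf 1=(1,\dots,1)$. Let $\mathcal C$ be $\mathbb C[x]$, $\mathbb C\{x\}$ or $\mathbb C[[x]]$, and let $\mathcal R$ be the ring of differential operators over $\mathcal C$. Ideals of operators are always left ideals.

Fix a weight $u\in\mathbb R_{<0}^n$ whose coordinates are linearly independent over $\mathbb Q$. The *order* of $\alpha\in\mathbb Q^n$, or of $x^\alpha$, is $u\cdot\alpha$. Distinct exponents have distinct orders. A *grid* is a finitely generated submonoid of $\mathbb Q^n$ whose non-zero elements have negative order; compare [vdH]. A grid has only finitely many elements above any given order.

For an abelian group $R$, let $R((x))$ be the group of series $f=\sum r_\alpha x^\alpha$ whose support $\operatorname{Supp}f$ lies in a translate of a grid. A non-zero series has a leading term, whose order is denoted by $\operatorname{ord}f$. We put $\operatorname{ord}0=-\infty$. By Dickson's lemma, if $\operatorname{ord}f\le u\cdot\beta$, then $\operatorname{Supp}f\subset\beta+G$ for some grid $G$.

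Write $y_i=\log x_i$ and put
$$\mathcal N=\mathbb C[y]((x)),\qquad \theta_i(gx^\alpha)=\Big(\alpha_ig+\frac{\partial g}{\partial y_i}\Big)x^\alpha .$$
For $\Phi\in\mathcal N$, operators act on the free module $e^\Phi\mathcal N$ by $\theta_i(e^\Phi f)=e^\Phi(\theta_if+f\,\theta_i\Phi)$. Series of negative order can be exponentiated inside $\mathcal N$. Thus $e^\Phi=e^\phi f$, where $\phi$ is the *finite* sum of the terms of $\Phi$ of order $\ge0$ and $f\in\mathcal N$ has leading term $1$.

For $s>0$, give $(x,\partial)$ the weight $w(s)=(u,-u+s\mathbf 1)$, so that each $\theta_i$ has weight $s$. An ideal $I\subset\mathcal R$ has an initial ideal $\operatorname{in}_{w(s)}(I)\subset\mathbb C[x,\xi]$, generated by the parts of highest weight of its elements. Setting $x=\mathbf 1$ gives an ideal
$$J_s(I)\subset\mathbb C[\xi].$$
We write $V(J)$ for the zero set of a polynomial ideal $J$.

**Note.**

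- McDonald [McD] solved algebraic equations by Puiseux series supported in cones. Kapranov's theorem and its extension to ideals [MS] say that zeros of initial ideals lift to solutions. Statements (A) and (B) below are the differential counterparts.
- The Gröbner deformation method of [SST] gives a basis of series solutions of a regular holonomic ideal. The theorems of [Ke, Mo] describe flat meromorphic connections of finite rank.
- Aroca and Cano [AC] extended the Newton polygon algorithm to one linear partial differential equation. As recalled in [Gr], they also found operators with no solution of the form they consider.
- Grigoriev [Gr] solved non-holonomic systems in two variables by fractional-derivatives series over a differentially closed field. He showed that such solutions need not exist in three variables.
- Tropical sets of ideals in the Weyl algebra are polyhedral; see Hsiao [Hs].

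Our results hold for every $n$, every ideal $I\subset\mathcal R$ and every $u$ as above.

**(A) Existence.** *The ideal $I$ has a solution $e^\Phi$ with $\Phi\in\mathcal N$ if and only if $I\cap\mathcal C=0$.*

**(B) Lifting.** *Let $s>0$. There is a solution $e^\Phi$ with $\operatorname{ord}\Phi<s$ if and only if $0\in V(J_s(I))$. If $s=u\cdot\alpha$ with $\alpha\in\mathbb Q^n$, and $c\in\mathbb C$, there is a solution $e^\Phi$ with $\operatorname{ord}(\Phi-cx^\alpha)<s$ if and only if $c\alpha\in V(J_s(I))$.*

**(C) Completeness.** *An operator $P\in\mathcal R$ annihilates all solutions of $I$ in all the modules $e^\Phi\mathcal N$ if and only if $aP\in I$ for some non-zero $a\in\mathcal C$.*

**(D) Growth.** *Suppose $I\cap\mathcal C=0$. Let $\sigma(u)$ be the infimum of $\max(0,\operatorname{ord}\Phi)$ over the solutions $e^\Phi$. There is a finite rational polyhedral fan with support $\mathbb R^n_{\le0}$ such that $\sigma$ is given on each maximal cone by a rational linear form.*

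Section 2 contains the division lemmas. Section 3 proves Turrittin's theorem over a skew field and deduces the non-resonant step. Section 4 treats resonance. In Section 5 we show that Newton's method terminates, prove (A)–(D), and give examples.

## 2. Division and initial ideals over Puiseux series

Let $k\subset\mathbb C$ be an algebraically closed field. Put $K=k((x))$, which is a field, and $A=K\langle\theta_1,\dots,\theta_n\rangle$.

We shall sometimes replace the $\theta_i$ by another basis of their $k$-span. We then change $y$ linearly so that it stays dual to $\theta$, and we define $\alpha_i$ by $\theta_ix^\alpha=\alpha_ix^\alpha$.

### 2.1. Division and standard bases

An additive map $d:R((x))\to R'((x))$ is *controlled* by a grid $G$ if $\operatorname{Supp}(df)\subset\operatorname{Supp}f+G$ for all $f$. Its *leading part* at $\alpha$ is the map $d_\alpha:R\to R'$ which sends $r$ to the coefficient of $x^\alpha$ in $d(rx^\alpha)$.

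**Lemma 2.1.1 (Division).** *Let $R((x))\xrightarrow{d}R'((x))\xrightarrow{d'}R''((x))$ be controlled by $G$, with $d'd=0$ and $\ker d'_\alpha=\operatorname{im}d_\alpha$ for all $\alpha$. Then every $f\in R'((x))$ can be written*
$$f=dq+f',\qquad \operatorname{Supp}q\subset\operatorname{Supp}f+G,\qquad\operatorname{ord}(d'f')=\operatorname{ord}f'.$$
*In particular $\ker d'=\operatorname{im}d$, and every element of $\operatorname{im}d'$ has a preimage of the same order.*

*Proof.* Let $rx^\alpha$ be the leading term of $f$. If $d'_\alpha r\ne0$, stop. Otherwise write $r=d_\alpha r_0$, subtract $d(r_0x^\alpha)$, and repeat. All supports stay in $\operatorname{Supp}f+G$. So either the process stops or the orders tend to $-\infty$. ∎

Now let $\Delta=\kappa((x))$ be either $K$ or one of the skew fields of §3.1. Here $\kappa$ is a commutative field, and leading terms multiply in the usual way. Let $B=\bigoplus_\nu\Delta T^\nu$ be a ring in which $[T_i,a]$ and $[T_i,T_j]$ lie in $\Delta$ for $a\in\Delta$. Give $T_i$ a weight $s_i=u\cdot\gamma^i\ge0$, with $\gamma^i\in\mathbb Q^n$, and assume
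$$\operatorname{ord}[T_i,a]\le\operatorname{ord}a,\qquad\operatorname{ord}[T_i,T_j]\le s_i+s_j .$$
Put $\operatorname{ord}\sum a_\nu T^\nu=\max_\nu(\operatorname{ord}a_\nu+\sum s_i\nu_i)$. Reordering a product shows that $\operatorname{ord}(PQ)\le\operatorname{ord}P+\operatorname{ord}Q$.

Let $\Delta^\circ$ and $B^\circ$ be the subrings of elements of order $\le0$. Let $\bar B$ be the quotient of $B^\circ$ by the elements of negative order. For a subspace $I\subset B$, let $\bar I$ be the image of $I\cap B^\circ$, and let $I_l$ be the set of elements of $I$ of degree $\le l$ in $T$.

In the next two lemmas we assume that $\bar B$ is commutative. It is then the polynomial ring over $\kappa$ in the classes $\xi_i$ of $x^{-\gamma^i}T_i$.

**Lemma 2.1.2 (Standard bases).** *Every ideal $I\subset B$ has a column of generators $P=(P_1,\dots,P_r)^{\mathrm t}$ in $B^\circ$ whose classes generate $\bar I$. There is a matrix $Q$ over $B^\circ$ with $QP=0$ whose rows reduce to generators of the relations among the $\bar P_i$.*

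*Proof.* Gaussian elimination, with pivots of maximal order, gives a basis of $I_l$ made of elements of order $0$ with independent classes. So $\dim_\kappa\overline{I_l}=\dim_\Delta I_l$. It follows that any elements of $I_l\cap B^\circ$ whose classes span $\overline{I_l}$ generate $I_l\cap B^\circ$ over $\Delta^\circ$.

The ideal $\bigoplus_l\overline{I_l}\,h^l$ of the polynomial ring $\kappa[h,h\xi]$ has finitely many generators $\bar P_ih^{l_i}$, with $P_i\in I_{l_i}\cap B^\circ$. Hence $I\cap B^\circ=\sum B^\circ P_i$.

If $\sum\bar Q_i\bar P_i=0$, then $\sum Q_iP_i$ has negative order. It therefore equals $\varepsilon\sum Q'_iP_i$, with $Q_i'\in B^\circ$ and $\varepsilon\in\Delta$ of negative order. The row $(Q_i-\varepsilon Q_i')$ lifts the relation. ∎

**Lemma 2.1.3.** *Suppose that all $s_i=0$ and that $B$ acts on $\mathcal N$. Suppose that $B^\circ$ acts by controlled maps, with the following leading parts:*

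- *for $a\in\Delta^\circ$, multiplication by $\iota(\bar a)$, where $\iota:\kappa\to\mathbb C$ is an embedding;*
- *for $T_j$, those of $X_j$, where the $X_j$ are independent $\mathbb C$-linear combinations of the $\theta_i$.*

*Then $\mathcal N$ is an injective $B$-module. Every ideal $I$ with $0\in V(\bar I)$ annihilates a series with leading term $1$.*

*Proof.* The $\mathbb C[\theta]$-module $\mathbb C[y]x^\alpha$ is the injective hull of the residue field at $\alpha$. Since $\mathbb C[\theta]$ is flat over $\bar B$, this module is injective over $\bar B$. So Lemma 2.1.1 applies to
$$\mathcal N\xrightarrow{P}\mathcal N^r\xrightarrow{Q}\mathcal N^{r'},$$
with $P,Q$ as in Lemma 2.1.2. Exactness for every $I$ gives Baer's criterion.

If $0\in V(\bar I)$, then $P\cdot1$ has negative order and is killed by $Q$. Hence $P\cdot1=Pq$ with $\operatorname{ord}q<0$, and $I$ annihilates $1-q$. ∎

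### 2.2. Back to the Gröbner fan

Let $\mathbf s\in\mathbb R^n_{>0}$ and $P=\sum a_\nu\theta^\nu\in A$. Put $\operatorname{ord}_{\mathbf s}P=\max(\operatorname{ord}a_\nu+\mathbf s\cdot\nu)$. Let $\operatorname{in}_{\mathbf s}P\in k[\xi]$ be the sum of the terms $\operatorname{lc}(a_\nu)\xi^\nu$ which attain the maximum, where $\operatorname{lc}$ denotes the leading coefficient. Initial forms are multiplicative.

The initial forms of the elements of an ideal $I\subset A$ span an ideal $J_{\mathbf s}(I)$. It equals $\bar I$ when $s_i=u\cdot\gamma^i$. We abbreviate the weight $s\mathbf 1$ to $s$.

The same definitions apply to exterior powers of $A_l$, where weights and degrees add under $\wedge$. For $\eta\in\mathbb R^n$ and $J\subset k[\xi]$, let $\operatorname{in}_\eta(J)$ be the ideal of forms of highest $\eta$-weight. The next lemma adapts the state polytope of [BM]; compare [MS, Chapter 2].

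**Lemma 2.2.1.** *Let $I\subset A$ be an ideal. There is an integer $l_0$, depending only on the function $l\mapsto\dim_KI_l$, such that the following hold for a Plücker vector $\Omega$ of $I_{l_0}$.*

1. *$\operatorname{in}_{\mathbf s}\Omega$ is a Plücker vector of the span of the initial forms of $I_{l_0}$, and this span generates $J_{\mathbf s}(I)$.*
2. *$J_{\mathbf s+\varepsilon\eta}(I)=\operatorname{in}_\eta(J_{\mathbf s}(I))$ for small $\varepsilon>0$.*
3. *For $s$ outside a finite subset of $u\cdot\mathbb Q^n$, the ideal $J_s(I)$ is homogeneous and locally constant in $s$.*

*Proof.* Let $U_l$ be the span of the initial forms of $I_l$. Gaussian elimination gives a basis of $I_l$ whose initial forms are a basis of $U_l$. This proves the assertion on Plücker vectors. It also shows that the ideal $\bigoplus U_lh^l$ of $k[h,h\xi]$ has Hilbert function $\dim I_l$.

Only finitely many monomial ideals have a given Hilbert function [Mac]. So all homogeneous ideals with this Hilbert function are generated in degrees at most some $l_0$. This gives (1).

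The ideal $\bigoplus\operatorname{in}_\eta(U_l)h^l$ has the same Hilbert function, so $\operatorname{in}_\eta(U_{l_0})$ generates $\operatorname{in}_\eta(J_{\mathbf s}(I))$. Now (2) follows from $\operatorname{in}_{\mathbf s+\varepsilon\eta}\Omega=\operatorname{in}_\eta\operatorname{in}_{\mathbf s}\Omega$.

Finally, write $\Omega=\sum\Omega_l$ by degree. Then $\operatorname{in}_s\Omega$ is the sum of the leading coefficients of those $\Omega_l$ for which $\operatorname{ord}\Omega_l+ls$ is maximal. This gives (3). ∎

For $\phi\in K$, put $P^\phi=e^{-\phi}Pe^\phi$. This is a $K$-linear automorphism of $A$ which preserves degrees. If $\phi=cx^\alpha$ and $s=u\cdot\alpha>0$, it preserves $\operatorname{ord}_s$, and
$$\operatorname{in}_s(P^\phi)(\xi)=\operatorname{in}_s(P)(\xi+c\alpha).\tag{1}$$

**Lemma 2.2.2.** *Let $k=\mathbb C$ and let $I\subset\mathcal R$ be an ideal. Then $J_s(AI)=J_s(I)$. Moreover $P\in\mathcal R$ lies in $AI$ if and only if $aP\in I$ for some non-zero $a\in\mathcal C$.*

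*Proof.* We have $x^a\partial^b=x^{a-b}(\theta^b+\text{terms of lower degree})$. Hence $\operatorname{in}_sP=(\operatorname{in}_{w(s)}P)|_{x=\mathbf 1}$ for $P\in\mathcal R$.

A non-zero element of $AI$ is a sum $\sum a_jP_j$ with $a_j\in K$ and $P_j\in I$. Truncating the $a_j$ far enough does not change its initial form. It can then be written $\sum x^\beta Q_\beta$, with $Q_\beta\in I$ and the $\beta$ distinct modulo $\mathbb Z^n$. These summands cannot cancel, so the initial form is a sum of some of the $\operatorname{in}_sQ_\beta$.

For the second assertion, let $E\subset K$ be the fraction field of $\mathcal C$. Then $A=K\otimes_EE\mathcal R$ and $AI=K\otimes_EEI$, so $AI\cap E\mathcal R=EI$. ∎

## 3. Without resonance, the initial variety meets the line

This section is devoted to the following statement.

**Theorem 3.0.1.** *Let $I\subset A$ be an ideal, let $s=u\cdot\alpha>0$, and suppose $J=J_s(I)\ne(1)$. If $\alpha\notin V(\operatorname{in}_{\mathbf 1}(J))$, then $V(J)$ meets the line $k\alpha$.*

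### 3.1. Rings of symbols

We use a variant of the symbol calculus of [SKK]. Fix $\gamma^1,\dots,\gamma^n\in\mathbb Q^n$ with $s_i=u\cdot\gamma^i>0$. Put $\mathbf s=(s_i)$ and $s=\min s_i$, and let $G_0$ be the grid generated by the $-\gamma^i$.

Let $R$ be a commutative $k[\xi]$-algebra with commuting derivations $\partial/\partial\xi_i$ and $\partial/\partial y_i$; the latter are zero in this section. On $R((x))$ define
$$D_i=x^{-\gamma^i}\frac{\partial}{\partial\xi_i},\qquad
\delta_j(rx^\alpha)=\Big(\alpha_jr+\frac{\partial r}{\partial y_j}-\sum_i\gamma^i_j\,\xi_i\frac{\partial r}{\partial\xi_i}\Big)x^\alpha .$$
These $2n$ derivations commute. Therefore the Leibniz product
$$a\circ b=\sum_{\nu\in\mathbb N^n}\frac1{\nu!}\,(D^\nu a)(\delta^\nu b)$$
is associative. From now on $R((x))$ carries this product.

The terms with $\nu\ne0$ are supported in $\operatorname{Supp}a+\operatorname{Supp}b+(G_0\setminus0)$. So leading terms multiply as usual, multiplication by an element of order $\le0$ is controlled, and
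$$\operatorname{ord}[a,b]\le\operatorname{ord}a+\operatorname{ord}b-s.\tag{2}$$
Also, $[\lambda,\cdot\,]$ is controlled whenever $\operatorname{ord}\lambda\le s$.

We have $[\xi_jx^{\gamma^j},b]=\delta_jb$. Thus $\theta_j\mapsto\xi_jx^{\gamma^j}$ defines a homomorphism $A\to R((x))$. When $k[\xi]\subset R$, the image of $P$ has order $\operatorname{ord}_{\mathbf s}P$ and leading coefficient $\operatorname{in}_{\mathbf s}P$.

Fix $F\subset\{1,\dots,n\}$, and let $\kappa$ be an algebraic closure of $k(\xi_i:i\in F)$. Put
$$R_F=\kappa[\xi_j:j\notin F],\qquad\Delta=\kappa((x)),\qquad\mathcal S=R_F((x)),\qquad B=\Delta\langle\theta_j:j\notin F\rangle .$$
Geometric series show that $\Delta$ is a skew field. We have $A\subset B\subset\mathcal S$.

**Lemma 3.1.1.** *For an ideal $I\subset A$, the leading coefficients of the elements of $\mathcal SI$ lie in $J_{\mathbf s}(I)R_F$. Moreover $B$ is a flat right $A$-module.*

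*Proof.* Take $P,Q$ for $I$ as in Lemma 2.1.2. The complex
$$\mathcal S^{r'}\xrightarrow{\cdot Q}\mathcal S^r\xrightarrow{\cdot P}\mathcal S$$
has exact leading parts, because $R_F$ is flat over $k[\xi]$. Lemma 2.1.1 gives the first assertion.

Apply the same argument to $A_F=K\langle\theta_i:i\in F\rangle$ and $\Delta$. It shows that the relations over $\Delta$ among the generators of an ideal of $A_F$ are generated by relations over $A_F$. So $\Delta$ is flat over $A_F$, and $B=\Delta\otimes_{A_F}A$ is flat over $A$. ∎

### 3.2. Turrittin's theorem over $\Delta$

Consider an Ore extension $\Delta\langle T\rangle$ in which $[T,\cdot\,]$ is a controlled derivation of $\Delta$. The *slope* of $P=T^m+a_1T^{m-1}+\dots+a_m$ is the maximum of $0$ and the numbers $(\operatorname{ord}a_i)/i$. The second part of the next lemma rests on a Hensel lemma of the kind proved in [Ro].

**Lemma 3.2.1.**

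1. *Let $P$ be the minimal polynomial of a non-zero vector $v$ in a $\Delta\langle T\rangle$-module of finite dimension over $\Delta$. Its slope is the least $\rho\ge0$ such that the coordinates of $T^Nv$ have order at most $N\rho+O(1)$.*
2. *If $P$ is irreducible and $a_1=0$, then its slope is $0$.*

*Proof.* Let $\rho=u\cdot\beta$ be the slope, and give $T$ the weight $\rho$. Division by $P$ does not increase orders, so the remainder of $T^N$ has order at most $N\rho$.

Suppose $\rho>0$. Identify $rx^\alpha T^i$ with $r\tau^ix^{\alpha+i\beta}$. Operators then become series with coefficients in $\kappa[\tau]$, and their leading terms multiply commutatively. The leading coefficient $q$ of $P$ is monic of degree $m$ and differs from $\tau^m$. It does not divide $\tau^N$, so the remainder of $T^N$ has order exactly $N\rho$. This proves (1).

If moreover $a_1=0$, the roots of $q$ have sum zero and are not all zero. So $q=q_1q_2$, with $q_1,q_2$ monic and coprime, of degrees $m_1,m_2>0$. Choose a grid $G$ which controls $[T,\cdot\,]$ and contains $G_0$, $-\beta$ and $\operatorname{Supp}P-m\beta$.

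Start with $P_i=q_ix^{m_i\beta}$. If $rx^{m\beta+g}$ is the leading term of $P-P_1P_2$, then $\deg r<m$. Write $r=r_1q_2+q_1r_2$ with $\deg r_i<m_i$, add $r_ix^{m_i\beta+g}$ to $P_i$, and repeat. The exponents $g$ stay in $G\setminus0$ and their orders decrease. In the limit $P=P_1P_2$, which proves (2). ∎

**Proposition 3.2.2.** *Let $I\subset A$ be an ideal. Suppose that $\gamma^j=\gamma$ for all $j\notin F$, where $u\cdot\gamma=s$. Suppose that $R_F/J_{\mathbf s}(I)R_F$ is non-zero and finite-dimensional over $\kappa$. Then there are elements*
$$\lambda_j=\ell_jx^\gamma+(\text{terms of order}<s)\in\Delta\qquad(j\notin F)$$
*such that the operators $T_j=\theta_j-\lambda_j$ have the following properties.*

1. *$\operatorname{ord}[T_i,T_j]\le0$.*
2. *Give the $T_j$ weight $0$. Some $B$-module contains a vector $v\ne0$ such that $Iv=0$ and $L=B^\circ v$ is free of finite rank over $\Delta^\circ$.*
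3. *Put $\ell_i=\xi_i$ for $i\in F$. Then $\ell\in\kappa^n$ is a zero of $J_{\mathbf s}(I)$.*

*Proof.* **Step 1: a module of finite dimension.** By Lemma 3.1.1, $\mathcal S/\mathcal SI\ne0$. Let $b_1,\dots,b_e\in R_F$ give a basis of $R_F/J_{\mathbf s}(I)R_F$, and let $P_1,\dots,P_r$ be a standard basis of $I$. Apply Lemma 2.1.1, with $d'=0$, to
$$\Delta^e\oplus\mathcal S^r\to\mathcal S,\qquad(a,q)\mapsto\sum a_l\circ b_l+\sum q_i\circ P_i .$$
It shows that each $f\in\mathcal S$ is congruent modulo $\mathcal SI$ to some $\sum a_l\circ b_l$ with $\operatorname{ord}a_l\le\operatorname{ord}f$.

Thus $B\cdot1\subset\mathcal S/\mathcal SI$ has finite dimension over $\Delta$. Let $M$ be a simple quotient of this $B$-module, and let $v$ be the image of $1$. For $Q\in B$, the element $\theta_j^NQ$ has order $Ns+O(1)$ in $\mathcal S$. So for every $w\in M$ the coordinates of $\theta_j^Nw$ have order at most $Ns+O(1)$.

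**Step 2: one operator at a time.** Fix $j\notin F$, a simple $\Delta\langle\theta_j\rangle$-submodule $W\subset M$, and $w\in W\setminus0$. The minimal polynomial $\theta_j^m+a_1\theta_j^{m-1}+\cdots$ of $w$ is irreducible. Its slope is at most $s$, by Lemma 3.2.1(1).

Put $\lambda_j=-a_1/m$. Then $\operatorname{ord}\lambda_j\le s$, so $[T_j,\cdot\,]$ is controlled. Written in terms of $T_j$, the polynomial has no term of degree $m-1$. By Lemma 3.2.1 its slope is $0$, and the orders of the coordinates of $T_j^Nw$ are bounded above. The same bound holds, up to a constant, for $T_j^NQw$ with $Q\in\Delta\langle T_j\rangle$. Hence every vector of $W$ is killed by a monic polynomial in $T_j$ over $\Delta^\circ$.

Let $M'$ be the largest $\Delta\langle\theta_j\rangle$-submodule of $M$ whose composition factors are all isomorphic to $W$. For $i\notin F$, the map $M'\to M/M'$ induced by $\theta_i$ is $\Delta\langle\theta_j\rangle$-linear. It is zero by the maximality of $M'$. So $M'$ is a $B$-submodule, and $M'=M$. It follows that $v$ is killed by a monic polynomial $H_j(T_j)$ over $\Delta^\circ$, of some degree $m_j$.

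**Step 3: a common lattice.** The commutators $\omega_{ij}=[T_i,T_j]$ lie in $\Delta$. Let $\rho$ be the maximum of $0$ and the numbers $\frac12\operatorname{ord}\omega_{ij}$. Give all $T_j$ the weight $\rho$, and put $L=B^\circ v$.

Suppose $\nu_j\ge m_j$, and let $\nu'$ be obtained from $\nu$ by subtracting $m_j$ from $\nu_j$. Then $T^\nu-T^{\nu'}H_j$ has degree less than $|\nu|$ and order at most $\rho|\nu|$. By induction on the degree, $L$ is finitely generated over the valuation ring $\Delta^\circ$. So $L$ is free, and a basis of $L$ is a basis of $M$.

In this basis the matrix $C_j$ of $T_j$ has entries of order at most $\rho$, and
$$\omega_{ij}\,\mathrm{Id}=[T_i,C_j]-[T_j,C_i]+C_jC_i-C_iC_j ,$$
where the brackets act on the entries. We take traces, following the idea of Gabber's proof of involutivity [Ga]. The trace of $C_jC_i-C_iC_j$ is a sum of commutators of entries. So (2) gives
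$$\operatorname{ord}\omega_{ij}\le\max(\rho,\,2\rho-s).$$
If $\rho>0$, this is less than $2\rho$ for all $i,j$, against the definition of $\rho$. Hence $\rho=0$, which proves the first two properties.

**Step 4: the point $\ell$.** Let $P=\sum p_\nu T^\nu$ be a non-zero element of $I$. Then
$$\operatorname{ord}p_0\le\max_{\nu\ne0}\operatorname{ord}p_\nu .$$
Indeed, otherwise $Pv=0$ would give $v\in\mathfrak mL$, where $\mathfrak m$ is the maximal ideal of $\Delta^\circ$. Since $\mathfrak mL$ is stable under $B^\circ$, we would get $L=\mathfrak mL$, which is false.

In $\mathcal S$, the leading term of $T_j$ is $(\xi_j-\ell_j)x^\gamma$. So $\operatorname{in}_{\mathbf s}P$ is the sum of the terms $\operatorname{lc}(p_\nu)(\xi-\ell)^\nu$ for which $\operatorname{ord}p_\nu+s|\nu|$ is maximal. The index $\nu=0$ is not among them. ∎

### 3.3. Proof of Theorem 3.0.1

Choose the basis $\theta$ so that $\alpha$ has coordinates $(1,0,\dots,0)$. By hypothesis, $J$ contains a polynomial which is monic in $\xi_1$. So the projection of $V(J)$ to the coordinates $\xi_2,\dots,\xi_n$ is finite, and its image $Y$ is closed. We must show that $0\in Y$.

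By Noether normalization, after a linear change of $\theta_2,\dots,\theta_n$, the variety $Y$ is finite and surjective over the coordinates indexed by some $F\subset\{2,\dots,n\}$. Apply Proposition 3.2.2 with all $\gamma^i=\alpha$. For $j\notin F$ and $j\ne1$,
$$[T_1,T_j]=-\delta_1\lambda_j+\delta_j\lambda_1+[\lambda_1,\lambda_j].$$

For $i\ge2$, the derivation $\delta_i$ kills $\kappa x^\alpha$. Also $D_1$ kills $\Delta$. Hence $\ell_1x^\alpha$ and $\ell_jx^\alpha$ commute, and by (2) the last two terms have order less than $s$. The left side has order at most $0$. Comparing coefficients of $x^\alpha$ gives Euler's equation
$$\sum_{i\in F}\xi_i\frac{\partial\ell_j}{\partial\xi_i}=\ell_j .$$
The same equation holds trivially for $j\in F$.

So the prime ideal of the polynomials over $k$ which vanish at $(\ell_2,\dots,\ell_n)$ is stable under the Euler derivation. It is therefore homogeneous, and its zero set contains $0$. This zero set lies in $Y$, by Proposition 3.2.2(3). ∎

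## 4. A resonant system has a solution

From now on $k$ is countable. We say that a solution $e^\Phi$ of an ideal of $A$ is *good* if $e^\Phi\mathcal N$ is an injective $A$-module.

**Theorem 4.0.1.** *Let $I\subset A$ be an ideal and let $0<a<b$. Suppose that $J=J_s(I)$ is independent of $s\in(a,b)$ and has a zero in $\mathbb Q^n\setminus0$. Then $I$ has a good solution $e^\Phi$ with $\operatorname{ord}\Phi<b$.*

### 4.1. Reduction to finite rank

The ideal $J$ is homogeneous, by Lemma 2.2.1(3). So we may rescale its rational zero $\alpha$ to have $s=u\cdot\alpha\in(a,b)$. Choose the basis $\theta$ so that $\alpha$ has coordinates $(1,0,\dots,0)$. For a small rational $\varepsilon>0$ with $(1+\varepsilon)s<b$, put
$$\gamma^1=(1+\varepsilon)\alpha,\qquad\gamma^2=\dots=\gamma^n=\alpha .$$

By Lemma 2.2.1(2), $J_{\mathbf s}(I)=\operatorname{in}_{(1,0,\dots,0)}(J)$. This ideal is generated by products $\xi_1^mf(\xi_2,\dots,\xi_n)$ with $f$ homogeneous. Since $J$ vanishes at $\alpha$, every such $f$ has positive degree. So these $f$ generate a proper ideal.

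Apply Noether normalization to this ideal. After a linear change of $\theta_2,\dots,\theta_n$, the hypotheses of Proposition 3.2.2 hold for some $F=\{1,\dots,p\}$. Let $T_j$, $\ell$, $v$ and $L$ be as in that proposition.

The derivation $D_1$ lowers orders by more than $s$, and $\delta_i(\ell_jx^\alpha)=0$ for $i\ge2$. So in any ring of symbols containing $\mathcal S$, the Leibniz formula gives
$$[T_j,f]=\delta_jf-\sum_{i=2}^p\frac{\partial\ell_j}{\partial\xi_i}\,\delta_if+(\text{terms of order}<\operatorname{ord}f).\tag{3}$$

**Lemma 4.1.1.** *Give the $T_j$ weight $0$. Then $\bar B$ is commutative. After adding elements of $\kappa$ to the $T_j$, we have $0\in V(\overline{BI})$.*

*Proof.* For $i\ge2$, $\delta_i$ kills $\kappa$. By (3), the classes $\bar T_j$ commute with $\kappa$. So they act $\kappa$-linearly on the non-zero finite-dimensional space $L/\mathfrak mL$. Their commutators are scalars of trace zero, hence zero.

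The ideal $\overline{BI}$ kills the class of $v$, which generates $L/\mathfrak mL$. So it is a proper ideal, and we translate one of its zeros to the origin. ∎

We make this translation. It changes neither $B^\circ$ nor $\ell$, and we have $\operatorname{ord}[T_i,T_j]<0$.

### 4.2. The action of symbols on exponentials

Since $k$ is countable, there is a $k$-embedding $\iota:\kappa\to\mathbb C$. Put $c_i=\iota(\ell_i)$ and $R'=\mathbb C[y][[\xi-c]]$. The Taylor map
$$r\longmapsto\sum_\nu\iota\Big(\frac{\partial^\nu r}{\partial\xi^\nu}\Big)\frac{(\xi-c)^\nu}{\nu!}\qquad(r\in\kappa)$$
extends to an embedding $R_F\subset R'$ which fixes each $\xi_i$ and respects the derivations. So $\mathcal S'=R'((x))$ contains $\mathcal S$. It also contains $\mathcal N$ as a commutative subring. Put
$$\Phi_0=\frac{c_1}{1+\varepsilon}\,x^{(1+\varepsilon)\alpha}+(c_2y_2+\dots+c_ny_n)\,x^\alpha,\qquad Z_i=\theta_i-\theta_i(\Phi_0).$$

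**Lemma 4.2.1.** *We have $\mathcal S'=\mathcal N\oplus\sum\mathcal S'Z_i$. The projection $\pi:\mathcal S'\to\mathcal N$ is controlled, and its leading parts are evaluation at $\xi=c$.*

*Proof.* The leading term of $x^{-\gamma^i}Z_i$ is $\xi_i-c_i$. Division by these elements, as in Lemma 2.1.1, leaves a remainder in $\mathcal N$ with controlled support.

The $\xi_i-c_i$ form a regular sequence in $R'$. Their Koszul relations lift to $\mathcal S'$, because the $Z_i$ commute. As in Lemma 3.1.1, the leading coefficients of $\sum\mathcal S'Z_i$ therefore vanish at $\xi=c$. So the sum is direct, and the leading parts of $\pi$ are as stated. ∎

Let $\Psi\in\mathcal N$ have order less than $s$. The derivation $[\,\cdot\,,\Psi]$ of $\mathcal S'$ is controlled and lowers orders by a fixed positive amount. Its exponential $E_\Psi$ is a controlled automorphism whose leading parts are the identity. It fixes $\mathcal N$, sends $\theta_i$ to $\theta_i+\theta_i(\Psi)$, and satisfies $E_{\Psi+\Psi'}=E_\Psi E_{\Psi'}$. Hence
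$$Q*f=\pi\big(E_\Psi(Q)\circ f\big)$$
is an action of $\mathcal S'$ on $\mathcal N$. As an $A$-module, this is $e^{\Phi_0+\Psi}\mathcal N$.

For $j\notin F$, put
$$r_j(\Psi)=T_j*1,\qquad X_j=\theta_j-\sum_{i=2}^p\iota\Big(\frac{\partial\ell_j}{\partial\xi_i}\Big)\theta_i .$$
The $X_j$ are linearly independent. Since $\pi$ is left $\mathcal N$-linear,
$$T_j*f=r_j(\Psi)f+\pi E_\Psi[T_j,f].\tag{4}$$
The last term is a controlled function of $f$. By (3), it has the same leading parts as $X_j$.

### 4.3. Proof of Theorem 4.0.1

We first construct $\Psi$ such that all $r_j(\Psi)$ have negative order. Start with $\Psi=0$. The leading coefficient $\xi_j-\ell_j$ of $T_j$ vanishes at $c$, so $\operatorname{ord}r_j(0)<s$.

Suppose that $\max_j\operatorname{ord}r_j(\Psi)=u\cdot\beta$ lies in $[0,s)$. Let $f_j\in\mathbb C[y]x^\beta$ be the term of $r_j=r_j(\Psi)$ with exponent $\beta$. The series
$$[T_i,T_j]*1=T_i*r_j-T_j*r_i$$
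has negative order. When we expand it by (4), the products $r_ir_j$ cancel. Its term with exponent $\beta$ gives $X_if_j=X_jf_i$.

The module $\mathbb C[y]x^\beta$ is injective over the polynomial ring in the $X_j$. So it contains an element $g$ with $X_jg=-f_j$ for all $j$. Then
$$r_j(\Psi+g)=\pi E_\Psi\Big(T_j+[T_j,g]+\tfrac12[[T_j,g],g]+\cdots\Big).$$
By (2), the iterated commutators have order at most $2u\cdot\beta-s$, which is less than $u\cdot\beta$. Thus $r_j(\Psi+g)=r_j+X_jg$ up to terms of order less than $u\cdot\beta$. Replacing $\Psi$ by $\Psi+g$ therefore lowers $\max_j\operatorname{ord}r_j$.

This process is finite. Choose a grid $G$ which controls $\pi$ and contains $-\alpha$, $-\varepsilon\alpha$ and the sets $\operatorname{Supp}T_j-\alpha$. Then $G_0\setminus0\subset-\alpha+G$. If $\operatorname{Supp}\Psi\subset\alpha+G$, it follows that $G$ controls $E_\Psi$, and so $\operatorname{Supp}r_j(\Psi)\subset\alpha+G$. By induction all the exponents $\beta$ lie in $\alpha+G$. This set has only finitely many elements of order $\ge0$.

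For the final $\Psi$, formula (4) shows that $T_j$ acts by a controlled map with the leading parts of $X_j$. An element $z\in\Delta^\circ$ acts by a controlled map with leading parts $\iota(\bar z)$. So Lemmas 2.1.3 and 4.1.1 apply to the action of $B$. The module $\mathcal N$ is injective over $B$, and $BI$ annihilates a series $f$ with leading term $1$.

Since $B$ is flat over $A$, this module is also injective over $A$. Hence $\Phi=\Phi_0+\Psi+\log f$ gives a good solution, and $\operatorname{ord}\Phi\le(1+\varepsilon)s<b$. ∎

## 5. Zeros of initial ideals lift to solutions

All the main results will follow from the next theorem.

**Theorem 5.0.1.** *Let $I\subset A$ be an ideal and let $s>0$. If $0\in V(J_s(I))$, then $I$ has a good solution $e^\Phi$ with $\operatorname{ord}\Phi<s$.*

### 5.1. Newton's method

Put $\phi_0=0$ and $t_0=s$. Suppose that we have $\phi_i\in K$ of order less than $s$, and $t_i\in(0,s]$, such that $0\in V(J_{t_i}(I'))$ for $I'=I^{\phi_i}$. If $e^\Phi$ is a good solution of $I'$, then $e^{\phi_i+\Phi}$ is a good solution of $I$. There are three cases.

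**Case 1: $0\in V(J_t(I'))$ for all $t\in(0,t_i]$.** Give the $\theta_j$ weight $0$, so that $\bar A=k[\theta]$. An element of $I'$ with class $1$ would have $\operatorname{in}_t=1$ for small $t>0$. So $\overline{I'}$ is a proper ideal and has a zero $\mu\in k^n$. Apply Lemma 2.1.3 to $T_j=\theta_j-\mu_j$ acting on $e^{\mu\cdot y}\mathcal N$. We obtain a good solution $e^\Phi$ of $I'$ with $\operatorname{ord}\Phi\le0$, and we stop.

In the other two cases, let $t_{i+1}$ be the supremum of the $t\in(0,t_i]$ for which $0\notin V(J_t(I'))$. By Lemma 2.2.1(2), the condition $0\in V(J_t(I'))$ persists when $t$ decreases slightly. So $t_{i+1}<t_i$, and $J=J_{t_{i+1}}(I')$ does not vanish at $0$.

On the other hand, $\operatorname{in}_{\mathbf 1}(J)$ equals $J_t(I')$ for $t$ slightly larger than $t_{i+1}$, so it vanishes at $0$. Thus $J$ is proper and not homogeneous. By Lemma 2.2.1(3), $t_{i+1}=u\cdot\alpha^{i+1}$ for some $\alpha^{i+1}\in\mathbb Q^n$.

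**Case 2: $\alpha^{i+1}\in V(\operatorname{in}_{\mathbf 1}(J))$.** Apply Theorem 4.0.1 to a small interval just above $t_{i+1}$. We obtain a good solution $e^\Phi$ of $I'$ with $\operatorname{ord}\Phi<s$, and we stop.

**Case 3: $\alpha^{i+1}\notin V(\operatorname{in}_{\mathbf 1}(J))$.** Theorem 3.0.1 gives $c_{i+1}\in k$ with $c_{i+1}\alpha^{i+1}\in V(J)$. Put
$$\phi_{i+1}=\phi_i+c_{i+1}x^{\alpha^{i+1}}.$$
By (1), $0\in V(J_{t_{i+1}}(I^{\phi_{i+1}}))$, and we continue.

### 5.2. Proof of Theorem 5.0.1

It remains to show that Case 3 cannot occur forever. Suppose that it does.

Let $\Omega$ be as in Lemma 2.2.1. Let $\Omega^i=\sum_l\Omega^i_l$ be its image under $P\mapsto P^{\phi_i}$, decomposed by degree. Conjugation preserves the numbers $\dim I_l$, so $\Omega^i$ plays the same role for $I^{\phi_i}$.

Let $\nabla_i$ be the operator induced on the exterior power by $c_i\sum_j\alpha^i_j\,\partial/\partial\xi_j$. It lowers the degree by one. By (1), the vectors $\Omega^{i-1}$ and $\Omega^i$ have the same $\operatorname{ord}_{t_i}$, and
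$$\operatorname{in}_{t_i}\Omega^i=\exp(\nabla_i)\operatorname{in}_{t_i}\Omega^{i-1}.\tag{5}$$
So these two initial forms have the same highest degree $m_i$. Moreover $\Omega^{i-1}_{m_i}$ and $\Omega^i_{m_i}$ have the same leading term.

Since $t_{i+1}<t_i$, the integer $m_{i+1}$ is at most the lowest degree occurring in $\operatorname{in}_{t_i}\Omega^i$. Hence there are $i_0\ge1$ and $m$ such that, for all $i\ge i_0$, we have $m_i=m$ and $\operatorname{in}_{t_i}\Omega^i$ is homogeneous. After multiplying $\Omega$ by a monomial, $\operatorname{ord}\Omega^i_m=0$ for all $i\ge i_0$.

Let $i>i_0$. The vector $\operatorname{in}_{t_i}\Omega^{i-1}$ is not homogeneous, because the ideal $J_{t_i}(I^{\phi_{i-1}})$ is not. By (5), it is the image of a homogeneous vector of degree $m$ under $\exp(-\nabla_i)$. So its component of degree $m-1$ is non-zero. This means that $\operatorname{ord}\Omega^{i-1}_{m-1}=t_i$, and therefore
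$$\alpha^i\in\operatorname{Supp}\Omega^{i-1}_{m-1}.\tag{6}$$

Put $\beta=\alpha^{i_0}$. We have $\operatorname{ord}\Omega^{i_0}_l\le(m-l)\,u\cdot\beta$ for all $l$. So there is a grid $G$ containing $-\beta$ such that, for $i=i_0$,
$$\operatorname{Supp}\Omega^i_l\subset(m-l)\beta+G\quad\text{for all }l.\tag{7}$$

Suppose that (7) holds for $i-1$. Then $\alpha^i\in\beta+G$, by (6). Conjugation by $\exp(c_ix^{\alpha^i})$ sends $\theta^\nu$ to $\sum_\mu b_{\nu\mu}\theta^\mu$, where $b_{\nu\mu}$ is a polynomial in $x^{\alpha^i}$ of degree at most $|\nu|-|\mu|$. As $-\beta\in G$, the support of $b_{\nu\mu}$ lies in $(|\nu|-|\mu|)\beta+G$. So (7) holds for $i$.

Thus the $\alpha^i$ with $i>i_0$ are infinitely many distinct elements of $\beta+G$ of positive order. This is impossible. ∎

### 5.3. Proof of (A)–(D)

Let $I\subset\mathcal R$ be generated by $P_1,\dots,P_r$. Choose a countable algebraically closed field $k\subset\mathbb C$ containing all their Taylor coefficients. For (B) we also put $c$ in $k$, and for (C) the Taylor coefficients of $P$. Let $I_k=\sum AP_i$. It has the same solutions as $I$.

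*Proof of (B).* By Lemma 2.2.2, $J_s(I_k)\subset J_s(I)$. Sufficiency follows from Theorem 5.0.1, applied to $I_k$ or, using (1), to $I_k^\phi$ with $\phi=cx^\alpha$.

Conversely, let $e^\Phi$ be a solution with $\operatorname{ord}\Phi\le s$. Let $\eta_i\in\mathbb C[y]$ be the coefficient of the term of order $s$ in $\theta_i\Phi$, or $0$ if there is none. The series $e^{-\Phi}\theta^\nu(e^\Phi)$ has order at most $s|\nu|$, and its coefficient in that order is $\eta^\nu$. So the coefficient of $e^{-\Phi}P(e^\Phi)$ in order $\operatorname{ord}_sP$ is $(\operatorname{in}_sP)(\eta)$. Hence
$$q(\eta)=0\quad\text{for all }q\in J_s(I).\tag{8}$$
In the two situations of (B), we have $\eta=0$ and $\eta=c\alpha$. ∎

*Proof of (A).* We claim that every proper ideal $I'\subset A$ has a good solution. Gaussian elimination gives a basis of $I'_{l_0}$ whose parts of highest degree have linearly independent initial forms. These forms have positive degree, since $I'\cap K=0$. For large $s$ they are the initial forms of the basis elements, so they generate $J_s(I')$. Thus $0\in V(J_s(I'))$, and Theorem 5.0.1 proves the claim.

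If $I\cap\mathcal C=0$, then $I_k$ is proper by Lemma 2.2.2, so it has a solution. The converse holds because $\mathcal N$ is a domain. ∎

*Proof of (C).* If $aP\in I$ with $a\ne0$, then $P$ kills every solution, because $\mathcal N$ is a domain.

Otherwise $P\notin I_k$, by Lemma 2.2.2. The annihilator of its class $[P]\in A/I_k$ is then a proper ideal. By the claim, it has a good solution $e^\Phi$. This gives a homomorphism $A[P]\to e^\Phi\mathcal N$ which sends $[P]$ to $e^\Phi$. By injectivity it extends to $A/I_k$. The image of $1$ is a solution of $I$ which $P$ does not annihilate. ∎

The same argument shows that the modules $e^\Phi\mathcal N$ detect every non-zero element of any $A$-module. So existence and completeness extend to systems in several unknown functions.

*Proof of (D).* Extending coefficients does not change the solutions, so we may take $\mathcal C=\mathbb C[[x]]$. The local Gröbner fan of the homogenization of $I$ consists of finitely many rational polyhedral cones, and the initial ideal is constant on the relative interior of each of them ([ACG], [BT, Section 3]). Setting the homogenizing variable equal to $1$ in this initial ideal gives $\operatorname{in}_w(I)$.

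So the pairs $(u,s)$ for which $\operatorname{in}_{w(s)}(I)$ vanishes at $(\mathbf 1,0)$ form a finite union of relatively open rational polyhedral cones. By (B), $\sigma$ is the lower envelope of this set. It is therefore piecewise linear with rational coefficients. ∎

For an ideal of the Weyl algebra, the ideals $J_s(I)$ and the function $\sigma$ can be obtained from the algorithms of [BT, Section 5].

### 5.4. Examples

If $e^\Phi$ is a solution and $\Phi$ has leading term $g(y)x^\beta$ with $s=u\cdot\beta>0$, then (8) holds with $\eta_i=\beta_ig+\partial g/\partial y_i$.

**Example 5.4.1 (Logarithms are necessary).** A solution $e^\Phi$ of $x_2\theta_1-1$ satisfies $\theta_1\Phi=x_2^{-1}$. So $\Phi$ contains $x_2^{-1}\log x_1$, a logarithmic term of positive order. For the operator $\theta_1-x_2$, the solution
$$x_1^{x_2}=\sum_m\frac{(x_2\log x_1)^m}{m!}$$
contains logarithms of unbounded degree.

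**Example 5.4.2 (The least growth need not be attained).** Let $P=x_1^2\theta_1\theta_2-1$, as in the Introduction. Then $J_s=(1)$ for $s<-u_1$ and $J_s=(\xi_1\xi_2)$ for $s>-u_1$. By (B), $\sigma(u)=-u_1$. A solution with $\operatorname{ord}\Phi=-u_1$ would give a polynomial $g$ with
$$\Big(\frac{\partial g}{\partial y_1}-g\Big)\frac{\partial g}{\partial y_2}=1 .$$
Both factors would be constants. The first then forces $g$ to be constant, so the second vanishes, a contradiction. Thus the increase of the exponent in Section 4 cannot be avoided.

**Example 5.4.3 (No ramification works for all weights).** Let
$$P=x_1^2x_2(\theta_1^3-2\theta_2^3)+x_1^2\theta_1\theta_2-1,\qquad a=-u_1<b=-u_2 ,$$
and put $q=\xi_1^3-2\xi_2^3$. The ideal $J_s$ has the following generator.

| $s<a$ | $s=a$ | $a<s<b$ | $s=b$ | $s>b$ |
|---|---|---|---|---|
| $1$ | $\xi_1\xi_2-1$ | $\xi_1\xi_2$ | $q+\xi_1\xi_2$ | $q$ |

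Let $gx^\beta$ be the leading term of $\Phi$ for a solution $e^\Phi$, and put $s=u\cdot\beta$. As in the previous example, $s>a$. The form $q$ has no zero in $\mathbb Q^2\setminus0$. So the terms of highest degree in $y$ in (8) exclude $s>b$, and they force $g$ to be constant if $s=b$. In that case $\beta=(0,-1)$, and (8) reads $2g^3=0$, which is impossible.

Hence $a<s<b$, and (8) gives $\beta_1\beta_2=0$. Either $\beta=(-t,0)$ with $1<t<b/a$, or $\beta=(0,-t)$ with $a/b<t<1$. As $b/a$ tends to $1$, the denominator of $t$ tends to infinity. So solutions exist for every weight by (A), but their ramification is unbounded, although the Gröbner fan is finite.
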